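\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{known}{Theorem A}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Ed}{\mathcal{E}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\pf}[1]{\bigskip\noindent\textit{\underline{Proof of #1}}\par\medskip}
\newcommand{\step}[2]{\medskip\textit{\underline{Step #1:} #2}\par\smallskip}

\title{\bf A Universal Exponent for the Metric Cotype Dichotomy from Dispersion of Random Objects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basic question about a metric space is how faithfully it can represent arbitrary finite sets of objects. Mendel and Naor proved that a space either contains all finite metric spaces almost isometrically, or distorts some $n$-point spaces by at least $(\log n)^{\alpha}$, with $\alpha>0$ depending on the space. The metric cotype dichotomy problem asks whether $\alpha$ can be taken to be a universal constant. We show that it can, and that $\alpha=1/2$ works. The proof compares two measures of dispersion of a random object whose law is designed for the purpose. The comparison is iterated, and a coupling lemma keeps the support of the law small. When the Fr\'echet variance and the metric variance satisfy a nontrivial inequality, we obtain a larger exponent that is an explicit function of their ratio. It equals $3/4$, up to lower order factors, for Alexandrov spaces of non-negative curvature, and $1-1/(2p)$ for $p$-Wasserstein spaces with $1<p\le2$. The previous exponents were $1/2$ and $1-1/p$.
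\end{abstract}

\noindent{\it Keywords:} Alexandrov curvature; Bi-Lipschitz distortion; Fr\'echet variance; Metric cotype; Metric variance; Wasserstein space

\section{Introduction}

Data that are known only through their mutual distances are often represented in a fixed metric space $(\M,d)$, such as a normed space, a manifold or a space of distributions. We assume throughout that $\M$ has at least two points. The quality of the best representation of a finite metric space $\Z$ is its distortion
\[
c_{\M}(\Z)=\inf\{\Lip(f)\,\Lip(f^{-1}) : f:\Z\to\M \text{ injective}\},
\]
and the worst case over all spaces with at most $n$ points is
\[
D_n(\M)=\sup_{|\Z|\le n}c_{\M}(\Z).
\]
The space $\M$ is \emph{universal} if $D_n(\M)=1$ for all $n$, as is the case for $\ell_\infty$. For Hilbert space, $D_n$ is of order $\log n$ (Bourgain, 1985; Linial et al., 1995).

Matou\v{s}ek (1992) showed that $D_n(\M)\to\infty$ whenever $\M$ is not universal. Arora et al.\ (2012) conjectured that the growth is then at least a power of $\log n$, and Mendel and Naor (2008) proved this with their theory of metric cotype. Their exponent depends on $\M$ and is not bounded away from zero. Whether there is one positive exponent that serves all non-universal spaces is the \emph{metric cotype dichotomy problem}; see Mendel (2009), Naor (2012) and Andoni et al.\ (2018).

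The usual test spaces cannot answer this question. Mendel and Naor use grids in $\ell_\infty^k$. These have at least $2^k$ points and embed into $\ell_q$ with distortion $k^{1/q}$, so the exponent they give is at most $1/q$. This limitation is unaffected by the recent sharp forms of the metric cotype inequality for particular spaces (Cheng et al., 2026; Jiao et al., 2026; Sun and Zhang, 2026). Expanders do not help either. Andoni et al.\ (2018) showed that the $p$-Wasserstein space $\mathcal W_p(\mathbb R^3)$ contains the $1/p$-th power of every finite metric almost isometrically, so it represents expanders with distortion $O((\log n)^{1-1/p})$. For $1<p\le2$ they also proved that $D_n$ is at least of this order. Had that bound been sharp, letting $p\to1$ would have answered the problem negatively. To our knowledge the problem has remained open.

Our bounds under curvature assumptions use two measures of dispersion studied by Song and M\"uller (2025). For a random object $X\in\M$ with independent copy $X'$, they compare the Fr\'echet variance and the metric variance,
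\begin{equation}\label{var}
V_F=\inf_{\xi\in\M}\E d^2(\xi,X),\qquad V_M=\tfrac12\E d^2(X,X'),
\end{equation}
and use the metric curvature $\rho=V_F/V_M-1$ to detect the geometry of $\M$. They emphasize that such a ratio of mean squared distances depends on both the space and the law of $X$. In their setting the law is given and the geometry is unknown. In ours, an inequality between two dispersions is known to hold in $\M$, and we design a law on an abstract finite space that violates it as strongly as possible for a given size of the support. For general $\M$ the inequality is that of Mendel and Naor. For the stronger bounds it is the comparison of $V_M$ with $V_F$ itself.

The paper makes the following contributions.

{\it Designs with small support (Section \ref{sec:design}).} Proposition \ref{prop:design} constructs, for every non-universal $\M$ and dyadic $\delta$, a finite space of log-cardinality $O(\delta^{-2}\log^2(2/\delta))$ with a random pair of points at distance about one that every $1$-Lipschitz map to $\M$ contracts to $\delta$. Only the implied constant depends on $\M$. Proposition \ref{prop:amp} combines this design with a second dispersion inequality.

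{\it Solution of the dichotomy problem (Section \ref{sec:main}).} Theorem \ref{thm:main} shows that every non-universal space satisfies $D_n(\M)\ge\sqrt{\log n}$ for all large $n$.

{\it Distortion and curvature (Section \ref{sec:curv}).} Theorem \ref{thm:curv} turns a bound on $V_M/V_F$ into a larger explicit exponent. Non-negatively curved spaces and Wasserstein spaces are treated in Section \ref{sec:ex}, and Section \ref{sec:disc} describes what remains open.

All proofs are given in the Supplement.

\section{Dispersion in non-universal spaces}

We write $[k]=\{1,\dots,k\}$ and $\mathbb Z_m=\mathbb Z/m\mathbb Z$, and denote coordinate vectors by $e_j$. For an integer $k\ge1$, an even integer $m\ge 2$ and $\beta>0$, consider the following condition.

\medskip
\textit{(C)} For every $F:\mathbb Z_m^k\to\M$,
\[
\frac1k\sum_{j=1}^k\E d^2\Big(F(U),F\big(U+\tfrac m2e_j\big)\Big)\le\beta^2m^2\,\E d^2\big(F(U),F(U+\epsilon)\big),
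\]
where $U$ and $\epsilon$ are independent and uniform on $\mathbb Z_m^k$ and $\{-1,0,1\}^k$, respectively.
\medskip

Condition \textit{(C)} compares the dispersion of $F$ along long coordinate moves with its dispersion along short diagonal moves. For the identity map of the torus with the supremum metric it forces $\beta\ge1/2$, so small values of $\beta$ are a real restriction on $\M$. The following result is the only property of general non-universal spaces that we use.

\begin{known}[Mendel and Naor, 2008, Theorem 1.5 and its proof in Section 6]
If $\M$ is not universal, there are $a,b,\Gamma\in(0,\infty)$ such that for every $k\ge1$, condition (C) holds with $\beta=\Gamma k^{-a}$ and some even $m\le\Gamma k^{b}$.
\end{known}

The polynomial bound on $m$ is needed only for the additional $\varepsilon$ in Theorem \ref{thm:main}. Everything else uses just one instance of \textit{(C)}, with $\beta=1/140$.

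\section{Designs with small support}\label{sec:design}

\subsection{Random blocks that are almost uniform}

Iterating \textit{(C)} gains a constant factor at each step. In the usual iteration each step also multiplies the dimension by $k$, and hence multiplies the logarithm of the number of points by at least $k$. This is why the resulting exponent depends on $\M$.

However, each application of \textit{(C)} involves only one block of coordinates, and an error is harmless if it is comparable to the contraction already achieved. It is therefore enough that each block separately can be made uniform, independently of the other blocks, by a small perturbation. This is possible with a support whose log-cardinality is only polylogarithmic in the number of blocks. Let $\T=\mathbb R/\mathbb Z$, and let $\|\cdot\|$ denote the supremum norm, or the supremum distance on a power of $\T$.

\begin{lem}\label{lem:block}
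Let $N,K\ge1$ be integers and $0<\eta\le1/2$. There is a finite set $S\subset(\T^K)^N$ with
\[
\log|S|\le C_K\,\eta^{-2}\log(2N)\log(2N/\eta),
\]
where $C_K$ depends only on $K$, that has the following property. For each $c\in[N]$, a uniform random element $W$ of $S$ can be coupled with a random element $W^c$ of $(\T^K)^N$ so that $\|W-W^c\|\le\eta$, and the $c$-th block of $W^c$ is uniform on $\T^K$ and independent of its other blocks.
\end{lem}

The proof uses almost orthogonal sign vectors, a standard device related to the lemma of Johnson and Lindenstrauss (1984).

\subsection{Contraction of a designed random pair}

Let $\Z\subset[0,1]^N$ be finite and equipped with the supremum distance. Let $\pi:[0,1]^N\to\Z$ be the nearest point map, with ties broken by a fixed ordering of $\Z$. For each $c\in[N]$ let $A_c$ be a random point of $[0,1]^N$ whose $c$-th coordinate is $0$, and put $B_c=A_c+e_c$. We call these data an \emph{$(N,\delta)$-design} for $\M$ if the following conditions hold.

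\medskip
\textit{(D1)} Almost surely, $A_c$ and $B_c$ lie within distance $\delta$ of $\Z$, for every $c$.

\textit{(D2)} For every $f:\Z\to\M$, $\displaystyle\ \frac1N\sum_{c=1}^N\E d^2\big(f(\pi A_c),f(\pi B_c)\big)\le\delta^2\,\Lip(f)^2$.
\medskip

By \textit{(D1)}, $\|\pi A_c-\pi B_c\|\ge1-2\delta$. Together with \textit{(D2)} this gives $c_{\M}(\Z)\ge(1-2\delta)/\delta$.

\begin{prop}\label{prop:design}
If $\M$ is not universal, there is a constant $C=C(\M)$ such that for every integer $L\ge0$ there is an $(N,2^{-L})$-design for $\M$ with
\[
\log N\le CL,\qquad \log|\Z|\le C\,4^L(L+1)^2 .
\]
\end{prop}

Each step of the construction halves $\delta$ and multiplies $N$ by $k$, but it only adds to $\log|\Z|$ the quantity in Lemma \ref{lem:block}. The parameters $k$ and $m$ thus affect the constant $C$ and not the rate $4^L$. Proposition \ref{prop:design} already yields $D_n(\M)\ge c\sqrt{\log n}/\log\log n$ for some $c=c(\M)>0$.

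\subsection{Combining a design with a graph}

Let $H$ be a finite connected graph with vertex set $V$, edge set $\Ed\neq\emptyset$, graph distance $d_H$ and degrees at most $\Delta\ge2$. Loops and multiple edges are allowed, and the endpoints of an edge $e$ are denoted by $e^-$ and $e^+$. Let $(U,U')$ be a random pair of vertices, and let $T\ge1$ and $\kappa>0$.

\medskip
\textit{(H1)} $\mathbb P\{d_H(U,U')\ge T\}\ge1/5$.

\textit{(H2)} For every $F:V\to\M$, $\displaystyle\ \E d\big(F(U),F(U')\big)\le\kappa T\Big\{\frac1{|\Ed|}\sum_{e\in\Ed}d^2\big(F(e^-),F(e^+)\big)\Big\}^{1/2}$.
\medskip

These conditions force a distortion of order $1/\kappa$ on $H$. The next result multiplies this by the factor $1/\delta$ of a design.

\begin{prop}\label{prop:amp}
Assume (H1) and (H2), and let $\Z$ carry an $(N,\delta)$-design for $\M$ with $\delta\le1/4$. Then there is a finite metric space $\Y$ with
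\[
c_{\M}(\Y)\ge\frac1{60\kappa\delta},\qquad
\log|\Y|\le\log|\Z|+\log|\Ed|+C_0\frac T\delta\log(2N\Delta),
\]
where $C_0$ is an absolute constant.
\end{prop}

The space $\Y$ consists of copies of $\Z$, each of which serves as part of an edge in $N$ different copies of $H$. Composing a large structure with a small one in this way is in the spirit of the replacement and zigzag products used by Mendel and Naor (2014). Shortcuts are excluded with random permutations, by an estimate of the kind used by Broder and Shamir (1987).

\section{Distortion of non-universal spaces}\label{sec:main}

\subsection{A universal exponent}

Applying Proposition \ref{prop:amp} to the torus in \textit{(C)} removes the iterated logarithm and gives our main result.

\begin{thm}\label{thm:main}
If $\M$ is not universal, there are $c,\varepsilon>0$, depending on $\M$, such that
\[
D_n(\M)\ge c\,(\log n)^{1/2+\varepsilon}\qquad\text{for all } n\ge2 .
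\]
In particular, for every metric space $\M$, either $D_n(\M)=1$ for all $n$, or $D_n(\M)\ge\sqrt{\log n}$ for all sufficiently large $n$.
\end{thm}

\subsection{The ratio of $V_M$ to $V_F$ controls the exponent}\label{sec:curv}

For $1\le p\le2$ and $\theta\ge1$, consider the following comparison of pairwise and centered dispersion.

\medskip
\textit{(V)} $\frac12\E d^p(X,X')\le\theta\,\E d^p(\xi,X)$ for all $\xi\in\M$ and all finitely supported $X\in\M$.
\medskip

For $p=2$ this says $V_M\le\theta V_F$. By the triangle inequality, \textit{(V)} holds in every metric space with $\theta=2^{p-1}$. Any smaller value gives an explicit exponent above $1/2$.

\begin{thm}\label{thm:curv}
Assume (V) with $\theta<2^{p-1}$, and put $\gamma=p^{-1}\log_2(2\theta)<1$. Then there is $c=c(\M,p,\theta)>0$ such that for all $n\ge3$,
\[
D_n(\M)\ge c\left(\frac{\sqrt{\log n}}{\log\log n}\right)^{2-\gamma}.
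\]
\end{thm}

Let $\rho_*$ be the infimum of the metric curvature $\rho$ over all finitely supported, non-constant random objects in $\M$. One always has $-1/2\le\rho_*\le0$. If $\rho_*>-1/2$, Theorem \ref{thm:curv} with $p=2$ and $\theta=1/(1+\rho_*)$ gives
\begin{equation}\label{rho}
D_n(\M)\ge(\log n)^{\frac34+\frac14\log_2(1+\rho_*)-o(1)} .
\end{equation}
The exponent increases from the universal value $1/2$ to $3/4$ as $\rho_*$ increases from $-1/2$ to $0$.

\section{Examples}\label{sec:ex}

\subsection{Example 1: Spaces of non-negative curvature}

In an Alexandrov space of non-negative curvature, \textit{(V)} holds with $p=2$ and $\theta=1$ (Lang and Schroeder, 1997; Sturm, 1999). This is the relation $V_M\le V_F$ in Theorem 3 of Song and M\"uller (2025).

\begin{cor}\label{cor:alex}
If $\M$ is an Alexandrov space of non-negative curvature, then $D_n(\M)\ge(\log n)^{3/4-o(1)}$.
\end{cor}

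The best previous bound that we know for this class is of order $\sqrt{\log n}$. It follows from Markov type 2 (Ohta, 2009) and the method of Linial et al.\ (2002).

\subsection{Example 2: Distributions with the Wasserstein distance}

\begin{cor}\label{cor:wass}
For $1<p\le2$ and every $s\ge1$, $D_n(\mathcal W_p(\mathbb R^s))\ge(\log n)^{1-\frac1{2p}-o(1)}$.
\end{cor}

Since $1-1/(2p)>1-1/p$, the distortion bound $(\log n)^{1-1/p}$ of Andoni et al.\ (2018) is not sharp for any $p\in(1,2]$.

\section{Discussion}\label{sec:disc}

Theorem \ref{thm:main} answers the metric cotype dichotomy problem affirmatively. As soon as one finite metric space cannot be represented almost isometrically in $\M$, the worst $n$-point space is distorted by at least the square root of the amount that occurs in Hilbert space. This covers all Banach spaces of finite cotype, with an exponent that does not deteriorate as the cotype grows.

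We have not determined the best universal exponent. It lies between $1/2$ and $1$, and the stronger question of whether $D_n(\M)$ is always at least a constant multiple of $\log n$ remains open. The value $1/2$ arises from the factor $\eta^{-2}$ in Lemma \ref{lem:block}. We also do not know whether the exponents in Theorem \ref{thm:curv} are sharp.

\clearpage
\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{S.\arabic{section}}
\renewcommand{\theequation}{S.\arabic{equation}}

\noindent{\large\bf Supplement}

\section{Proofs and technical results}

\pf{Lemma \ref{lem:block}}

Put $\eta_0=\eta/K$, $\ell=\lceil1/\eta_0\rceil$ and $r=\lceil4\eta_0^{-2}\log(2NK)\rceil$. Two independent uniform vectors in $\{-1,1\}^r$ have inner product exceeding $\eta_0r$ in absolute value with probability at most $2e^{-\eta_0^2r/2}\le2(2NK)^{-2}$, by Hoeffding's inequality. A union bound gives vectors $u_\alpha\in\{-1,1\}^r$, $\alpha\in[N]\times[K]$, with
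\[
|\langle u_\alpha,u_{\alpha'}\rangle|\le\eta_0r\qquad\text{for }\alpha\ne\alpha' .
\]
Define a homomorphism $\chi:\mathbb Z_{r\ell}^r\to(\T^K)^N$ by $\chi(v)_\alpha=\langle u_\alpha,v\rangle/(r\ell)$ modulo $1$, and let $S$ be its image. Then $S$ is a finite subgroup and $\log|S|\le r\log(r\ell)$, which gives the stated bound.

For $t\in[0,1)$, the $\alpha$-th coordinate of $\chi(\lfloor\ell t\rfloor u_\alpha)$ is $\lfloor\ell t\rfloor/\ell$, which is within $\eta_0$ of $t$. All its other coordinates are within $\eta_0$ of $0$. For $t\in[0,1)^K$, let $\iota_c(t)\in(\T^K)^N$ have $t$ in block $c$ and zero elsewhere. It follows that
\[
h_c(t)=\sum_{j=1}^K\chi\big(\lfloor\ell t_j\rfloor u_{(c,j)}\big)\in S
\qquad\text{satisfies}\qquad \|h_c(t)-\iota_c(t)\|\le K\eta_0=\eta .
\]
Let $W_0$ be uniform on $S$, and let $\zeta$ be uniform on $[0,1)^K$ and independent of $W_0$. Set
\[
W=W_0+h_c(\zeta),\qquad W^c=W_0+\iota_c(\zeta).
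\]
Then $W$ is uniform on the group $S$ and $\|W-W^c\|\le\eta$. Given $W_0$, block $c$ of $W^c$ is uniform on $\T^K$, while the other blocks are those of $W_0$. This proves the independence. \qed

\pf{Proposition \ref{prop:design}}

By Theorem A we can fix $k$ and $m$ such that \textit{(C)} holds with $\beta=1/140$. Apply \textit{(C)} to a random $F$ whose values are independent and uniform on two distinct points of $\M$, and take expectations. This gives $\beta m\ge1$, so $m\ge140$.

The set $\{0,1\}$ with $A_1=0$ is a $(1,1)$-design. Given an $(N,\delta)$-design with $\delta\le1$, we construct an $(Nk,\delta/2)$-design.

\step{1}{The new set}

Let $\phi:\T\to[0,1]$ equal $0$ on $[0,\frac14]$ and $1$ on $[\frac12,\frac34]$, and be linear in between. It is $4$-Lipschitz. Choose three arcs of $\T$, each of length $\frac13-\frac1{6k}$, separated by gaps of length $\frac1{6k}$. Let $\psi:\T\to[-1,1]$ equal $-1$, $0$ and $1$ on these arcs and be linear on the gaps. It is $12k$-Lipschitz. Both functions act on vectors coordinatewise.

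If $y$ is uniform on $\T^k$, then with probability at least $1/2$ all its coordinates lie in the three arcs. On this event, $\psi(y)$ is conditionally uniform on $\{-1,0,1\}^k$.

Write $w\in(\T^{2k})^N$ as $w=(x_c,y_c)_{c\in[N]}$ with $x_c,y_c\in\T^k$. For $z\in[0,1]^N$, let $\Phi(w,z)\in([0,1]^k)^N$ have $c$-th block
\[
\Phi(w,z)_c=\phi\Big(x_c+\frac{z_c}{m}\,\psi(y_c)\Big).
\]
Then
\begin{equation}\label{lip}
\|\Phi(w,z)-\Phi(w',z')\|\le52k\,\|w-w'\|+\frac4m\,\|z-z'\| .
\end{equation}
Let $S$ be given by Lemma \ref{lem:block} with $K=2k$ and $\eta=\delta/(52km)$. Put
\[
\Z'=\Phi(S\times\Z)\subset[0,1]^{Nk},
\]
and let $\pi'$ be its nearest point map.

\step{2}{Dispersion along short diagonal moves}

For each $c$, take the coupling $(W,W^c)$ of Lemma \ref{lem:block} independent of $A_c$, and define
\[
P_c=\Phi(W^c,A_c),\quad Q_c=\Phi(W^c,B_c),\quad
\hat P_c=\Phi(W,\pi A_c),\quad \hat Q_c=\Phi(W,\pi B_c).
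\]
The points $\hat P_c$ and $\hat Q_c$ belong to $\Z'$. By \eqref{lip} and \textit{(D1)},
\begin{equation}\label{near}
\|P_c-\hat P_c\|\le5\delta/m,\qquad \|Q_c-\hat Q_c\|\le5\delta/m .
\end{equation}
Hence $\|\pi'P_c-\hat P_c\|\le10\delta/m$, and likewise for $Q_c$.

Let $f:\Z'\to\M$, and write $\lambda=\Lip(f)$ and $g=f\circ\pi'$. For each $w\in S$, the map $z\mapsto f(\Phi(w,z))$ is $(4\lambda/m)$-Lipschitz on $\Z$. Apply \textit{(D2)} to this map and average over $w$. Since $W$ is uniform on $S$ for every $c$,
\[
\frac1N\sum_c\E d^2\big(f(\hat P_c),f(\hat Q_c)\big)\le(4\lambda\delta/m)^2 .
\]
Minkowski's inequality now gives
\begin{equation}\label{short}
\frac1N\sum_c\E d^2\big(g(P_c),g(Q_c)\big)\le(24\lambda\delta/m)^2 .
\end{equation}

\step{3}{Dispersion along long coordinate moves}

Fix $c$ and write the $c$-th block of $W^c$ as $(\tau,y)$. Since $A_c$ and $B_c$ differ only in coordinate $c$, the points $P_c$ and $Q_c$ agree outside block $c$. Denote their common part by $R_c$. It is a function of $A_c$ and the other blocks of $W^c$. Therefore $R_c$, $\tau$ and $y$ are independent, and $\tau$ and $y$ are uniform on $\T^k$. Listing block $c$ last,
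\[
P_c=\big(R_c,\phi(\tau)\big),\qquad Q_c=\big(R_c,\phi(\tau+\psi(y)/m)\big).
\]
Put $G_c(t)=g(R_c,\phi(t))$ for $t\in\T^k$. Restricting to the event that all coordinates of $y$ lie in the three arcs,
\[
\E d^2\big(G_c(\tau),G_c(\tau+\epsilon/m)\big)\le2\,\E d^2\big(g(P_c),g(Q_c)\big),
\]
where $\epsilon$ is uniform on $\{-1,0,1\}^k$ and independent of $(R_c,\tau)$.

Given $(R_c,\tau)$, apply \textit{(C)} to the map $u\mapsto G_c(\tau+u/m)$ on $\mathbb Z_m^k$, and then take expectations. As the law of $\tau$ is translation invariant,
\begin{equation}\label{long}
\frac1k\sum_{j=1}^k\E d^2\big(G_c(\tau),G_c(\tau+e_j/2)\big)\le2\beta^2m^2\,\E d^2\big(g(P_c),g(Q_c)\big).
\end{equation}

\step{4}{The new random points}

Let $A'_{(c,j)}$ have the law of $(R_c,\phi(\tau))$ conditioned on $\tau_j\in[0,\frac14]$, an event of probability $1/4$. On this event $\phi(\tau_j)=0$ and $\phi(\tau_j+\frac12)=1$. Thus the $(c,j)$-th coordinate of $A'_{(c,j)}$ vanishes, and
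\[
B'_{(c,j)}=A'_{(c,j)}+e_{(c,j)}=\big(R_c,\phi(\tau+e_j/2)\big).
\]
Before conditioning, both $(R_c,\phi(\tau))$ and $(R_c,\phi(\tau+e_j/2))$ have the law of $P_c$. By \eqref{near} they lie almost surely within $5\delta/m\le\delta/2$ of $\Z'$. This remains true after conditioning, which proves \textit{(D1)} with $\delta/2$.

Conditioning increases the expectation of a non-negative variable by a factor of at most $4$. By \eqref{short} and \eqref{long},
\[
\frac1{Nk}\sum_{c,j}\E d^2\big(g(A'_{(c,j)}),g(B'_{(c,j)})\big)\le8\cdot24^2\beta^2\lambda^2\delta^2\le\lambda^2(\delta/2)^2,
\]
because $32\cdot24^2=18432<140^2$. This proves \textit{(D2)} with $\delta/2$.

\step{5}{Cardinality}

After $L$ steps we have $N=k^L$ and $\delta=2^{-L}$. At the next step, Lemma \ref{lem:block} gives $\log|S|\le C'4^L(L+1)^2$, where $C'$ depends only on $k$ and $m$. Since $\log|\Z'|\le\log|\Z|+\log|S|$, summing over the steps proves the proposition. \qed

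\pf{Proposition \ref{prop:amp}}

\step{1}{The space $\Y$}

Subdivide every edge of $H$ once. The result is a bipartite graph $H'$ with vertex classes $V_0=V$ and $V_1=\Ed$. Its edge set $\Ed'$ has $2|\Ed|$ elements, its degrees are at most $\Delta$, and $d_{H'}=2d_H$ on $V$. Put
\[
R=\lfloor T/\delta\rfloor,\qquad D=2N\Delta,\qquad M=R+10R^2(D+1)^R .
\]
For $c\in[N]$ and $h\in\Ed'$ let $\sigma_{c,h}$ be a permutation of $[M]$, to be chosen in Step 2.

Consider a weighted graph with two kinds of vertices:
\begin{itemize}
\item \emph{cell points} $(h,i,z)$, where $h\in\Ed'$, $i\in[M]$ and $z\in\Z$;
\item \emph{junction points} $(c,v,i,z)$, where $c\in[N]$, $v\in V_s$ with $s\in\{0,1\}$, $i\in[M]$, and $z\in\Z$ satisfies $|z_c-s|\le\delta$.
\end{itemize}
Join $(h,i,z)$ to $(h,i,z')$ by an edge of length $\|z-z'\|$. Whenever $v$ is an endpoint of $h$ and the junction point exists, join $(h,i,z)$ to $(c,v,\sigma_{c,h}(i),z)$ by a \emph{connector} of length $\delta$.

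Let $\Y$ be the vertex set, with metric $d_{\Y}$ equal to the minimum of $T$ and the shortest path distance. Since $|V|\le2|\Ed|$, we have $|\Y|\le5NM|\Ed||\Z|$, which gives the stated bound on $\log|\Y|$.

\step{2}{Choice of the permutations}

Let $\mathcal I$ be the bipartite graph in which $h\in\Ed'$ is joined to $(c,v)$ whenever $c\in[N]$ and $v$ is an endpoint of $h$. Its degrees are at most $D$. To a walk in $\mathcal I$ we attach a word in the free group on symbols $s_{c,h}$, reading $s_{c,h}$ on a step $h\to(c,v)$ and $s_{c,h}^{-1}$ on a step $(c,v)\to h$. A word acts on $[M]$ by applying the corresponding permutations $\sigma_{c,h}^{\pm1}$ in order. Call $(c,v,i)$ \emph{bad} if some walk of length at most $R$ from $(c,v)$ has a word that is nontrivial in the free group and fixes $i$.

Choose the permutations independently and uniformly at random. Fix a nontrivial reduced word of length at most $R$, and reveal the trajectory of $i$ one step at a time. As long as no point has been repeated, the next value has not yet been revealed, because the word is reduced. It is therefore uniform on at least $M-R$ points, of which at most $R$ have been visited. Hence the word fixes $i$ with probability at most $R^2/(M-R)$. There are at most $(D+1)^R$ walks to consider, so each triple is bad with probability at most $1/10$.

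From now on let $c$ and $i$ be uniform on $[N]$ and $[M]$, independent of each other and of $(U,U')$. By averaging we can fix the permutations so that $(c,U,i)$ is bad with probability at most $1/10$. By \textit{(H1)}, the event
\[
\Omega=\{d_H(U,U')\ge T\text{ and }(c,U,i)\text{ is not bad}\}
\]
then has probability at least $1/10$.

\step{3}{Absence of shortcuts}

We claim that on $\Omega$, for every $z\in\Z$ with $z_c\le\delta$,
\begin{equation}\label{far}
d_{\Y}\big((c,U,i,z),(c,U',i,z)\big)=T .
\end{equation}
Suppose that a path of length less than $T$ joins these points. It uses at most $R$ connectors, which form a walk in $\mathcal I$ from $(c,U)$ to $(c,U')$ whose word fixes $i$. As $(c,U,i)$ is not bad, the word is trivial.

Forgetting the vertices of $H'$ turns this walk into a closed walk, based at $c$, in the complete bipartite graph between $[N]$ and $\Ed'$. The edges of that graph carry distinct free generators. The walk is therefore null-homotopic and lifts to a closed walk in the universal covering tree, rooted at a lift of $c$.

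Each visit to the root corresponds to a junction point with first entry $c$. Let $U=v_0,v_1,\dots,v_q=U'$ be the second entries of these junction points, in order. Between two consecutive visits, a walk in a tree leaves the root and returns to it along the same edge. Thus $v_l$ and $v_{l+1}$ are endpoints of one and the same $h\in\Ed'$, so they are equal or adjacent in $H'$. In particular, $v_l\ne v_{l+1}$ for at least $d_{H'}(U,U')\ge2T$ values of $l$.

For each such $l$, one of the two junction points has $z_c\le\delta$ and the other has $z_c\ge1-\delta$. Along any edge of the weighted graph, $z_c$ changes by at most the length of that edge. Hence the path has length at least $2T(1-2\delta)\ge T$. This contradiction proves \eqref{far}.

\step{4}{Contraction}

Let $f:\Y\to\M$ be injective and $\lambda=\Lip(f)$. Given $c$, draw $(z^0,z^1)=(\pi A_c,\pi B_c)$ independently of $(i,U,U')$. By \textit{(D1)}, $|z^s_c-s|\le\delta$ for $s=0,1$. We can therefore define a random map on the vertices of $H'$ by
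\[
F(v)=f(c,v,i,z^s),\qquad v\in V_s .
\]
If $h\in\Ed'$ joins $v\in V_0$ to $v'\in V_1$, and $i'=\sigma_{c,h}^{-1}(i)$, then
\[
d\big(F(v),F(v')\big)\le2\delta\lambda+d\big(f(h,i',z^0),f(h,i',z^1)\big).
\]
For fixed $h$, the index $i'$ is uniform and independent of $(c,z^0,z^1)$, and each map $z\mapsto f(h,i',z)$ is $\lambda$-Lipschitz on $\Z$. By \textit{(D2)} and Minkowski's inequality, $\E d^2(F(v),F(v'))\le(3\delta\lambda)^2$.

Each edge $e$ of $H$ consists of two edges of $H'$, so $\E d^2(F(e^-),F(e^+))\le(6\delta\lambda)^2$. Since $F$ is independent of $(U,U')$, condition \textit{(H2)} and Jensen's inequality give
\[
\E d\big(F(U),F(U')\big)\le6\kappa T\delta\lambda .
\]
As $\mathbb P(\Omega)\ge1/10$, some outcome in $\Omega$ has $d(F(U),F(U'))\le60\kappa T\delta\lambda$. By \eqref{far}, the corresponding points of $\Y$ are at distance $T$. Thus $\Lip(f)\Lip(f^{-1})\ge1/(60\kappa\delta)$. \qed

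\pf{Theorem \ref{thm:main}}

Here $c_1,c_2,C_1$ denote positive constants that depend only on $\M$. Let $L\ge2$ and $\delta=2^{-L}$, and take the design of Proposition \ref{prop:design}. With $a,b,\Gamma$ from Theorem A, put $k=\lceil\delta^{-1/(b+2)}\rceil$. Choose an even $m\le\Gamma k^b$ for which \textit{(C)} holds with $\beta=\Gamma k^{-a}$.

Let $H$ have vertex set $\mathbb Z_m^k$ and one edge from $u$ to $u+\epsilon$ for each $u\in\mathbb Z_m^k$ and $\epsilon\in\{-1,0,1\}^k$. Then $|\Ed|=(3m)^k$, and we may take $\Delta=2\cdot3^k$. Let $U$ be uniform and $U'=U+\frac m2e_J$, with $J$ independent and uniform on $[k]$. We have $d_H(U,U')=m/2$. Thus \textit{(H1)} holds with $T=m/2$, and \textit{(C)} gives \textit{(H2)} with $\kappa=2\Gamma k^{-a}$.

By the choice of $k$, both $k\log(3m)$ and $mk$ are $O(1/\delta)$. Also $\log(2N\Delta)=O(k+L)$. Proposition \ref{prop:amp} therefore yields a space $\Y_L$ with
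\[
\log|\Y_L|\le C_14^L(L+1)^2,\qquad c_{\M}(\Y_L)\ge c_1\,(2^L)^{1+a/(b+2)} .
\]
For large $n$, take the largest $L$ with $C_14^L(L+1)^2\le\log n$. Then
\begin{equation}\label{choice}
|\Y_L|\le n,\qquad 2^L\ge c_2\frac{\sqrt{\log n}}{\log\log n}.
\end{equation}
This proves the bound for large $n$ and any $\varepsilon<a/(2b+4)$. Since $D_n(\M)\ge1$, the remaining values of $n$ are covered by decreasing $c$. \qed

\pf{Theorem \ref{thm:curv}}

\step{1}{Dispersion of a random walk}

This step is the known doubling argument for Markov type; compare Ohta (2009) and Andoni et al.\ (2018). Let $k\ge4$ be a power of two, let $H$ be the hypercube $\{0,1\}^k$, and let $(Z_t)$ be the stationary simple random walk on $H$. For $F:\{0,1\}^k\to\M$, put $\Lambda(t)=\E d^p(F(Z_0),F(Z_t))$.

By reversibility, $Z_0$ and $Z_{2t}$ are independent and identically distributed given $Z_t$. Applying \textit{(V)} conditionally, with $\xi=F(Z_t)$, gives $\Lambda(2t)\le2\theta\Lambda(t)$. Hence $\Lambda(k)\le k^{\gamma p}\Lambda(1)$. Since $1\le p\le2$,
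\begin{equation}\label{walk}
\E d\big(F(Z_0),F(Z_k)\big)\le k^{\gamma}\big\{\E d^2(F(Z_0),F(Z_1))\big\}^{1/2}.
\end{equation}
On the other hand,
\[
\E d_H(Z_0,Z_k)=\frac k2\big\{1-(1-2/k)^k\big\}\ge0.43\,k .
\]
It follows that $c_{\M}(H)\ge0.43\,k^{1-\gamma}$. This is unbounded in $k$, so $\M$ is not universal and Proposition \ref{prop:design} applies.

\step{2}{Combination with a design}

As $d_H\le k$, we have $\mathbb P\{d_H(Z_0,Z_k)\ge k/4\}\ge(0.43-0.25)/0.75>1/5$. Thus \textit{(H1)} holds for $(U,U')=(Z_0,Z_k)$ and $T=k/4$. By \eqref{walk}, \textit{(H2)} holds with $\kappa=4k^{\gamma-1}$. Moreover $\Delta=k$ and $\log|\Ed|\le2k$.

Take $k=2^L$ with $L\ge2$, and the design of Proposition \ref{prop:design} with $\delta=2^{-L}$. Then $(T/\delta)\log(2N\Delta)=O(4^LL)$, and Proposition \ref{prop:amp} gives a space $\Y_L$ with
\[
\log|\Y_L|=O\big(4^L(L+1)^2\big),\qquad c_{\M}(\Y_L)\ge\frac{(2^L)^{2-\gamma}}{240}.
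\]
Choosing $L$ as in \eqref{choice} proves the bound for large $n$, and decreasing $c$ covers all $n\ge3$. \qed

\pf{Corollaries \ref{cor:alex} and \ref{cor:wass}}

Corollary \ref{cor:alex} is Theorem \ref{thm:curv} with $p=2$ and $\theta=1$, so that $\gamma=1/2$.

For Corollary \ref{cor:wass} we verify \textit{(V)} with $\theta=1$, which gives $\gamma=1/p$. Let $X=\mu_I$ and $X'=\mu_{I'}$, where $\mu_1,\dots,\mu_q\in\mathcal W_p(\mathbb R^s)$ and $I,I'$ are independent and identically distributed indices. Let $\xi\in\mathcal W_p(\mathbb R^s)$, and disintegrate an optimal coupling of $\xi$ and $\mu_l$ as $\xi(dy)K_l(y,\cdot)$.

Draw $Y\sim\xi$ independently of $(I,I')$. Given $(Y,I,I')$, draw $Y_1\sim K_I(Y,\cdot)$ and $Y_2\sim K_{I'}(Y,\cdot)$ independently. Given $Y$, the variables $Y_1$ and $Y_2$ are independent and identically distributed. For $p\le2$, the $p$-th power of the Euclidean distance is conditionally negative definite (Schoenberg, 1938). Applied to the difference between the conditional law of $Y_1$ and the point mass at $Y$, this gives
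\[
\E|Y_1-Y_2|^p\le2\,\E|Y_1-Y|^p=2\,\E d^p(\xi,X).
\]
Given $(I,I')$, the pair $(Y_1,Y_2)$ is a coupling of $X$ and $X'$. The left side is therefore at least $\E d^p(X,X')$, which proves \textit{(V)}. \qed

\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt}\small
\item Andoni, A., Naor, A. and Neiman, O. (2018). Snowflake universality of Wasserstein spaces. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51, 657--700.
\item Arora, S., Lov\'asz, L., Newman, I., Rabani, Y., Rabinovich, Y. and Vempala, S. (2012). Local versus global properties of metric spaces. \emph{SIAM J. Comput.} 41, 250--271. Conference version in SODA 2006.
\item Bourgain, J. (1985). On Lipschitz embedding of finite metric spaces in Hilbert space. \emph{Israel J. Math.} 52, 46--52.
\item Broder, A. and Shamir, E. (1987). On the second eigenvalue of random regular graphs. \emph{Proc. 28th FOCS}, 286--294.
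\item Cheng, Q., Wang, Y. and Xiang, B. (2026). Sharp metric cotype inequalities for $L_1$ via nonlinear cut smoothing. arXiv:2609.08749.
\item Jiao, Y., Luo, S. and Wu, L. (2026). The sharp scale inequality for the Schatten trace class. arXiv:2610.21445.
\item Johnson, W. B. and Lindenstrauss, J. (1984). Extensions of Lipschitz mappings into a Hilbert space. \emph{Contemp. Math.} 26, 189--206.
\item Lang, U. and Schroeder, V. (1997). Kirszbraun's theorem and metric spaces of bounded curvature. \emph{Geom. Funct. Anal.} 7, 535--560.
\item Linial, N., London, E. and Rabinovich, Y. (1995). The geometry of graphs and some of its algorithmic applications. \emph{Combinatorica} 15, 215--245.
\item Linial, N., Magen, A. and Naor, A. (2002). Girth and Euclidean distortion. \emph{Geom. Funct. Anal.} 12, 380--394.
\item Matou\v{s}ek, J. (1992). Ramsey-like properties for bi-Lipschitz mappings of finite metric spaces. \emph{Comment. Math. Univ. Carolin.} 33, 451--463.
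\item Mendel, M. (2009). Metric dichotomies. In \emph{Limits of Graphs in Group Theory and Computer Science}, 59--76. EPFL Press.
\item Mendel, M. and Naor, A. (2008). Metric cotype. \emph{Ann. of Math.} 168, 247--298.
\item Mendel, M. and Naor, A. (2014). Nonlinear spectral calculus and super-expanders. \emph{Publ. Math. IH\'ES} 119, 1--95.
\item Naor, A. (2012). An introduction to the Ribe program. \emph{Jpn. J. Math.} 7, 167--233.
\item Ohta, S. (2009). Markov type of Alexandrov spaces of non-negative curvature. \emph{Mathematika} 55, 177--189.
\item Schoenberg, I. J. (1938). Metric spaces and positive definite functions. \emph{Trans. Amer. Math. Soc.} 44, 522--536.
\item Song, W. and M\"uller, H.-G. (2025). Inference for dispersion and curvature of random objects. arXiv:2505.09844.
\item Sturm, K.-T. (1999). Metric spaces of lower bounded curvature. \emph{Expo. Math.} 17, 35--47.
\item Sun, L. and Zhang, Y. (2026). The linear scale in metric cotype for Alexandrov spaces of nonnegative curvature. arXiv:2609.08754.
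\end{list}

\end{document}
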